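\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GF}{GF}

\begin{document}

\title{On finite extensions of partial planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 51E15, 03C13; Secondary 05B15, 12K10, 51A35}

\keywords{Partial plane, partial linear space, finite projective plane, semifield, partial isomorphism, extension property for partial automorphisms (EPPA), ultrahomogeneous, locally finite}

\begin{abstract}
In this paper we prove that every finite partial plane embeds into a finite projective plane, which answers a question of Erd\H{o}s and Welsh. The plane can be taken to be a semifield plane of even order. In addition, we show that a partial isomorphism of a finite partial plane extends to a collineation of a finite projective plane as soon as it extends to a collineation of an infinite one. It follows that finite projective planes have the amalgamation property. Finally, we obtain a universal, ultrahomogeneous, locally finite projective plane, and show that its collineation group has a dense set of elements of finite order and a comeager conjugacy class.
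\end{abstract}

\maketitle

\section{Introduction}

A \textbf{partial plane} consists of a set of points, a set of lines, and an incidence relation between them such that two distinct points lie on at most one common line. It is a \textbf{projective plane} if any two points lie on a common line, any two lines have a common point, and there are four points no three of which are on a line. An \textbf{embedding} of partial planes is an injection which sends points to points and lines to lines, and preserves both incidence and nonincidence.

M.~Hall \cite{Hall} showed that every partial plane embeds into a projective plane. His construction adds the missing lines and points freely, and its result is in general infinite. Erd\H{o}s \cite{Er} and Welsh \cite{We} asked whether finiteness can be retained.

\begin{prob}[Erd\H{o}s, Welsh]\label{problem}
Does every finite partial plane embed into a finite projective plane?
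\end{prob}

Planes over fields do not suffice, since a partial plane can violate the theorem of Desargues. The closest earlier result known to us is due to Moorhouse--Williford \cite{MW}. They embedded every finite partial plane into a finite translation net, a structure in which two points still need not lie on a line. They also showed that Andr\'e nets of bounded dimension over the kernel do not contain all finite partial planes. Conant--Kruckman \cite{CK} met the problem in model theory, and proved that a positive answer is equivalent to the existence of a prime model for the theory of existentially closed projective planes.

Our first main result is a positive solution of Problem~\ref{problem}.

\begin{thm}\label{thmA}
Every finite partial plane embeds into a finite projective plane, which can be taken to be a semifield plane whose order is a power of $2$.
\end{thm}

In particular, a finite projective plane of any order is a subplane of a finite translation plane of even order.

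Our second result concerns symmetries. Hrushovski \cite{Hr} proved that the partial isomorphisms of a finite graph extend to automorphisms of a larger finite graph. Herwig--Lascar \cite{HL} considered classes defined by finitely many forbidden homomorphisms, and proved that partial isomorphisms which can be extended in some member of the class can be extended in a finite member. Etedadialiabadi--Gao \cite{EG} described the minimal such extensions in terms of coset spaces, and characterized the groups whose actions can be approximated in this way. These theorems do not apply to projective planes, whose axioms demand that points and lines exist. We show that the conclusion nevertheless holds for one partial isomorphism.

\begin{thm}\label{thmB}
Let $A$ be a finite partial plane and $p$ a partial isomorphism of $A$. If $p$ extends to an automorphism of some partial plane containing $A$, then $p$ extends to a collineation of a finite projective plane containing $A$.
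\end{thm}

The proof resembles the scheme of \cite{EG}, which goes back to \cite{HL}. There one expresses the relations of a structure as equations between cosets, and then alters the structure in a way that keeps the false equations false. Our proof has two steps. The first parallels the coset construction of \cite[Section 3]{EG} for the group $\mathbb{Z}$, and it reduces Theorem~\ref{thmB} to the case of an automorphism. In the second step we assign coordinates in a finite field to the elements of $A$, so that a point lies on a line exactly when the equation of the line holds modulo a certain additive subgroup $W$. We then alter the multiplication so that the relevant products move only within their cosets of $W$. This preserves all nonincidences, and there is enough freedom to make all incidences exact.

The altered multiplications are the presemifields of Kantor--Williams \cite{KW}. What is new here is the choice of coordinates, together with the observation that the parameters of these presemifields can be used for interpolation, one parameter for each incidence.

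In \cite[Section 4]{EG}, free amalgamation is alternated with finite extension to build ultraextensive structures. Our results make this procedure available for planes. Call a partial plane {\it complete} if any two distinct points lie on a common line and any two distinct lines have a common point. Call a projective plane {\it locally finite} if each of its finite subsets is contained in a finite subplane.

\begin{thm}\label{thmC}
There is a countable locally finite projective plane $U$, unique up to isomorphism, such that every finite projective plane embeds into $U$ and every isomorphism between finite complete substructures of $U$ extends to a collineation of $U$.
\end{thm}

\begin{thm}\label{thmD}
The elements of finite order are dense in $\Aut(U)$, and $\Aut(U)$ has a comeager conjugacy class.
\end{thm}

The paper has three further sections. Section~\ref{semifields} recalls the Kantor--Williams presemifields and their planes. In Section~\ref{extensions} we prove Theorems~\ref{thmA} and \ref{thmB} and draw some consequences. Section~\ref{amalgamation} treats amalgamation and contains the proofs of Theorems~\ref{thmC} and \ref{thmD}.

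\section{Semifield Planes\label{semifields}}

\subsection{Partial planes}

We regard a partial plane as a relational structure whose elements are its points and its lines. Substructures are always induced. We call $B$ an {\it extension} of $A$ if $A$ is a substructure of $B$, and we identify a structure with its image under an embedding when this is convenient. A {\it partial isomorphism} of $A$ is an isomorphism between two finite substructures of $A$. An automorphism of a projective plane is also called a {\it collineation}.

A {\it flag} is a pair $(P,L)$ in which the point $P$ lies on the line $L$. The flags are the edges of a bipartite graph, and the axiom for partial planes says that this graph has no $4$-cycle.

\subsection{The plane of a presemifield}

\begin{defn}
A finite {\it presemifield} is a nontrivial finite abelian group $(F,+)$ with a biadditive operation $*$ such that $x*y\neq 0$ whenever $x,y\neq 0$.
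\end{defn}

Given a finite presemifield, take $F\times F$ as a set of points. As lines take the sets $\{c\}\times F$ for $c\in F$ and the sets
$$ [y,b]=\{(x,v)\,:\, v=x*y+b\} $$
for $y,b\in F$. Multiplication by a nonzero element, on either side, is an injective additive map and hence a bijection. Therefore two distinct points are on exactly one line, and $[y,b]$ meets $[y',b']$ in exactly one point if $y\neq y'$. So we have an affine plane of order $|F|$. Its projective completion is denoted by $\Pi(F,*)$, and planes of this form are called {\it semifield planes}.

An automorphism $\sigma$ of $(F,+,*)$ induces a collineation of $\Pi(F,*)$ of the same order. It sends $(x,v)$ to $(\sigma(x),\sigma(v))$ and $[y,b]$ to $[\sigma(y),\sigma(b)]$.

\subsection{The Kantor--Williams presemifields}

Let $F=F_0\supseteq F_1\supseteq\cdots\supseteq F_n$ be finite fields of characteristic $2$ with $[F:F_n]$ odd. Let $T_i:F\to F_i$ be the trace map, so that $T_0$ is the identity. We will use the following facts.
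\begin{enumerate}
\item[(T1)] $T_i$ is $F_i$-linear, and $T_i(z)=z$ for $z\in F_i$.
\item[(T2)] $T_j\circ T_i=T_j$ for $i\leq j$.
\item[(T3)] $T_i$ commutes with all automorphisms of $F$. In particular, $T_i(z^2)=T_i(z)^2$.
\end{enumerate}
The second part of (T1) holds because $[F:F_i]$ is odd. Together with the transitivity of traces it gives (T2). Fact (T3) holds because $\Aut(F)$ is abelian.

\begin{prop}[Kantor--Williams \cite{KW}]\label{KWprop}
For any $\zeta_1,\dots,\zeta_n\in F$, the operation
\begin{equation}\label{product}
x*y=xy^2+\sum_{i=1}^n\bigl(T_i(\zeta_ix)\,y+\zeta_i\,T_i(xy)\bigr)
\end{equation}
makes $(F,+)$ into a presemifield.
\end{prop}

It is essential for us that the $\zeta_i$ are arbitrary, so we include the proof.

\begin{proof}
The operation is biadditive. Suppose that $x*y=0$ and $z=xy\neq 0$. Put $c_i=\zeta_ix$. Multiplying (\ref{product}) by $x$ gives
\begin{equation}\label{zero}
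z^2+\sum_{i=1}^n\bigl(T_i(c_i)\,z+c_i\,T_i(z)\bigr)=0.
\end{equation}
Let $j\geq 0$ be the largest index with $T_j(z)\neq 0$, and apply $T_j$ to (\ref{zero}). If $i\leq j$, then by (T1) and (T2) both $T_i(c_i)z$ and $c_iT_i(z)$ are sent to $T_j(T_i(c_i)T_i(z))$, so these terms cancel. If $i>j$, then $T_i(z)=0$ and $T_i(c_i)\in F_j$. Thus
$$ T_j(z)^2=T_j(z)\sum_{i>j}T_i(c_i), \quad\mbox{and so}\quad T_j(z)=\sum_{i>j}T_i(c_i). $$
Since $T_j(z)\neq 0$, we have $j<n$ and $T_j(z)\in F_{j+1}$. But then $T_{j+1}(z)=T_{j+1}(T_j(z))=T_j(z)\neq 0$, contrary to the choice of $j$.
\end{proof}

\section{Finite Extensions of Partial Planes\label{extensions}}

\subsection{The extension theorem}

The following theorem contains Theorem~\ref{thmB}. It also contains Theorem~\ref{thmA}, which is the case where $p$ is the identity.

\begin{thm}\label{main}
Let $A$ be a finite partial plane and $p$ a partial isomorphism of $A$. The following conditions are equivalent:
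\begin{enumerate}
\item[\rm (i)] $p$ extends to an automorphism of a partial plane extending $A$;
\item[\rm (ii)] $p$ extends to an automorphism of a finite partial plane extending $A$;
\item[\rm (iii)] $p$ extends to a collineation of a finite semifield plane which extends $A$ and whose order is a power of $2$.
\end{enumerate}
\end{thm}

The implication (iii)$\Rightarrow$(i) is trivial. We prove (i)$\Rightarrow$(ii) and (ii)$\Rightarrow$(iii) in turn. The two arguments are independent, and only the second is needed for Theorem~\ref{thmA}.

\subsection{Proof of Theorem~\ref{main} (i)$\Rightarrow$(ii)}

Let $D$ be a partial plane extending $A$ and let $h\in\Aut(D)$ extend $p$. Let $\Gamma$ be the structure with domain $\bigcup_{j\in\mathbb{Z}}h^j(A)$ whose flags are the images of the flags of $A$ under the powers of $h$. All these are flags of $D$. Hence $\Gamma$ is a partial plane extending $A$, and $h$ acts on it as an automorphism.

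Choose representatives $a_1,\dots,a_k$ of the orbits of $h$ on $\Gamma$, and let
$$H_i=\{j\in\mathbb{Z}\,:\,h^j(a_i)=a_i\}.$$
We identify the domain of $\Gamma$ with $\mathbb{Z}/H_1\sqcup\cdots\sqcup\mathbb{Z}/H_k$. Call the element $h^j(a_i)$ {\it periodic} if $H_i\neq 0$, and otherwise call $j$ its {\it height}. Let $R\geq 0$ bound the absolute values of the heights of the nonperiodic elements of $A$. Then the heights of two incident nonperiodic elements of $\Gamma$ differ by at most $2R$.

Fix an integer $N>8R$ which belongs to every nonzero $H_i$. Let
$$ B=\mathbb{Z}/(N\mathbb{Z}+H_1)\sqcup\cdots\sqcup\mathbb{Z}/(N\mathbb{Z}+H_k), $$
and let $\rho:\Gamma\to B$ be the quotient map. The points, lines and flags of $B$ are defined to be the images of those of $\Gamma$. Then $B$ is finite, and $h$ induces an automorphism $g$ of $B$ with $g\circ\rho=\rho\circ h$.

The fibers of $\rho$ are the orbits of $h^N$. Thus a periodic element is alone in its fiber, and the heights of two distinct elements of any other fiber differ by at least $N$. Moreover, flags can be lifted: if $\rho(a)$ is incident with $b\in B$, then $a$ is incident with an element of $\rho^{-1}(b)$. To see this, take a flag of $\Gamma$ above the given flag and translate it by a power of $h^N$.

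We claim that $\rho$ embeds $A$ into $B$. It is injective on $A$ because $N>2R$, and it preserves incidence. Suppose that $a,a'\in A$ and that $\rho(a)$ is incident with $\rho(a')$. If one of $a,a'$ is periodic, we may assume that $a'$ is. Lift the flag to get $a''$ which is incident with $a$ and in the fiber of $a'$. If $a'$ is periodic, then $a''=a'$. Otherwise $a,a',a''$ are all nonperiodic and the heights of $a'$ and $a''$ differ by at most $4R$, so again $a''=a'$. Hence $a$ is incident with $a'$, and the claim holds.

It remains to show that $B$ is a partial plane. Assume that $b_0,b_1,b_2,b_3$ is a $4$-cycle in $B$. If one of its vertices is the image of a periodic element, we may assume that $b_0$ is. By lifting four flags we obtain a walk $c_0,\dots,c_4$ in $\Gamma$ with $\rho(c_i)=b_i$ for $i<4$ and $\rho(c_4)=b_0$. If $c_0$ is periodic, then $c_4=c_0$. If not, then no $c_i$ is periodic and the heights of $c_0$ and $c_4$ differ by at most $8R$, so again $c_4=c_0$. The elements $c_0,\dots,c_3$ are distinct because their images are. They form a $4$-cycle in $\Gamma$, a contradiction.

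Thus $B$ is a finite partial plane extending $A$, and $g$ extends $p$. This proves (i)$\Rightarrow$(ii).

\subsection{Proof of Theorem~\ref{main} (ii)$\Rightarrow$(iii)}

We prove the following more precise statement.

\begin{prop}\label{completion}
Let $B$ be a finite partial plane, $g\in\Aut(B)$, and $r\geq 1$ an integer with $g^r=1$. Then $B$ embeds into a finite semifield plane, of order a power of $2$, in such a way that $g$ extends to a collineation of order $r$.
\end{prop}

For Theorem~\ref{thmA} one can take $r=1$, and then all statements about equivariance below are vacuous.

We first enlarge $B$. If it has no lines, add a line fixed by $g$. Then for every line $L$ add a new point $P_L$ which lies only on $L$, and let $g(P_L)=P_{g(L)}$. So we may assume that $B$ has $m\geq 1$ points and $n\geq 1$ flags, and that distinct lines have distinct sets of points. The letters $P,Q$ will range over the points of $B$, the letter $L$ over its lines, and $\varphi$ over its flags.

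Let $d=2r+1$, which is odd and coprime to $r$. Let
$$ F=F_0=\GF\bigl(2^{rd^{m+n}}\bigr), $$
and consider its subfields
$$ F_i=\GF\bigl(2^{rd^{n+1-i}}\bigr)\quad (1\leq i\leq n+1),\qquad E=\GF\bigl(2^{d^{m+n}}\bigr). $$
Write $K=F_{n+1}=\GF(2^r)$. The degree $[F:K]$ is odd, so the traces $T_i:F\to F_i$ satisfy (T1)--(T3). They are all $K$-linear. Since $r$ and $d$ are coprime, we have $KE=F$ and $E\cap F_i=\GF(2^{d^{n+1-i}})$ for $i\geq 1$. Let $\sigma$ be a generator of $\Gal(F/E)$. It has order $r$, and its restriction to $K$ generates $\Gal(K/\GF(2))$ because $E\cap K=\GF(2)$.

If $S$ is a set on which $g$ acts with $g^r=1$, we call a family $(u_s)_{s\in S}$ in $F$ {\it equivariant} if $u_{g(s)}=\sigma(u_s)$ for all $s$. For families with several indices the action is the diagonal one. We need three lemmas about such families.

\begin{lem}\label{matrix}
Let $g$ act on a set $S$ of size $k$, with $g^r=1$. There is an invertible matrix $(c_{s,j})_{s\in S,\,1\leq j\leq k}$ over $K$ each of whose columns is an equivariant family.
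\end{lem}

\begin{proof}
By taking block diagonal matrices we may assume that $S$ is the orbit of one element $s_0$. Then $k$ divides $r$. Let $\kappa$ generate the multiplicative group of $\GF(2^k)\subseteq K$. The orbit of $\kappa$ under $\sigma$ has exactly $k$ elements. So $c_{g^a(s_0),j}=\sigma^a(\kappa)^{j-1}$ is well-defined and gives an invertible Vandermonde matrix with equivariant columns.
\end{proof}

\begin{lem}\label{families}
There are equivariant families $(x_P)$ in $F$ and $(t_\varphi)$ in $F_1$ such that
\begin{enumerate}
\item[\rm (a)] the $m(m+1)/2$ products $x_Px_Q$, indexed by the unordered pairs $\{P,Q\}$ with $P=Q$ allowed, are linearly independent over $F_1$, and so are the $x_P$;
\item[\rm (b)] the $n\times n$ matrix $M=(T_i(t_\varphi))_{\varphi,\,1\leq i\leq n}$ is invertible over $F_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta$ generate the field $E$. Then $F_1(\theta)=F$, so $\theta$ has degree $d^m>2^m$ over $F_1$. Put $e_j=\theta^{2^{j-1}}$ for $1\leq j\leq m$. The integers $2^{i-1}+2^{j-1}$ for $i\leq j\leq m$ are distinct and at most $2^m$. Hence the products $e_ie_j$ for $i\leq j$ are linearly independent over $F_1$, as are the $e_j$. Apply Lemma~\ref{matrix} to the set of points and let
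$$ x_P=\sum_{j=1}^m c_{P,j}\,e_j. $$
This family is equivariant since $\sigma$ fixes each $e_j$. As $(c_{P,j})$ is invertible, the $x_P$ have the same span as the $e_j$, and the $x_Px_Q$ have the same span as the $e_ie_j$. Counting dimensions gives (a).

For $1\leq j\leq n$ choose $u_j\in (E\cap F_j)\setminus F_{j+1}$, and let $s_j=u_j+T_{j+1}(u_j)$. Then $s_j$ is a nonzero element of $F_j$ which is fixed by $\sigma$, and $T_{j+1}(s_j)=0$. By (T1) and (T2),
$$ T_i(s_j)=\left\{\begin{array}{ll} s_j, & \mbox{ if $i\leq j$,}\\ 0, & \mbox{ if $i>j$.}\end{array}\right. $$
So the matrix $(T_i(s_j))_{j,i}$ is triangular and invertible. Apply Lemma~\ref{matrix} to the set of flags and let
$$ t_\varphi=\sum_{j=1}^n c_{\varphi,j}\,s_j. $$
This is an equivariant family in $F_1$. Since the traces are $K$-linear, $M$ is the product of $(c_{\varphi,j})$ and $(T_i(s_j))_{j,i}$. This gives (b).
\end{proof}

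\begin{lem}\label{lifting}
Let $g$ act on finite sets $S$ and $J$, with $g^r=1$. Let $(u_s)_{s\in S}$ be an equivariant family in $F$ which is linearly independent over $F_1$, and let $(a_{j,s})_{j\in J,s\in S}$ be an equivariant family in $F_1$. Then there is an equivariant family $(z_j)_{j\in J}$ in $F$ with $T_1(u_sz_j)=a_{j,s}$ for all $j$ and $s$.
\end{lem}

\begin{proof}
The trace form of $F$ over $F_1$ is nondegenerate, so there are $z'_j\in F$ with $T_1(u_sz'_j)=a_{j,s}$ for all $j,s$. The trace from $K$ to $\GF(2)$ is onto, so there is $c\in K$ with $\sum_{k=0}^{r-1}\sigma^k(c)=1$. Let
$$ z_j=\sum_{k=0}^{r-1}\sigma^k\bigl(c\,z'_{g^{-k}(j)}\bigr). $$
Shifting $k$ modulo $r$ shows that $z_{g(j)}=\sigma(z_j)$. Also, by (T1) and (T3),
$$ T_1(u_sz_j)=\sum_{k=0}^{r-1}\sigma^k\Bigl(c\,T_1\bigl(u_{g^{-k}(s)}z'_{g^{-k}(j)}\bigr)\Bigr)=\sum_{k=0}^{r-1}\sigma^k(c)\,a_{j,s}=a_{j,s}. $$
So the family $(z_j)$ is as required.
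\end{proof}

Fix $(x_P)$ and $(t_\varphi)$ as in Lemma~\ref{families}. We now record the incidence relation of $B$ in three arrays with entries in $F_1$. Define
$$ \beta_L(Q)=\left\{\begin{array}{ll} t_{(Q,L)}^2, & \mbox{ if $Q$ is on $L$,}\\ 0, & \mbox{ otherwise,}\end{array}\right. $$
and
$$ \alpha_P(Q)=\left\{\begin{array}{ll} \beta_L(Q), & \mbox{ if $P\neq Q$ and $L$ is a line through $P$ and $Q$,}\\ 0, & \mbox{ if $P=Q$ or there is no such line.}\end{array}\right. $$
Here $\alpha_P(Q)$ is well-defined because $B$ is a partial plane. Finally, define
$$ \gamma_L(P,Q)=\left\{\begin{array}{ll} \alpha_P(Q)+\beta_L(Q), & \mbox{ if $P$ is on $L$,}\\ \alpha_Q(P)+\beta_L(P), & \mbox{ if $Q$ is on $L$,}\\ 1, & \mbox{ if neither is on $L$.}\end{array}\right. $$
The first two clauses agree when both apply, since both give $0$ if $P\neq Q$ and both give $t_{(P,L)}^2$ if $P=Q$. Thus $\gamma_L$ is well-defined and $\gamma_L(P,Q)=\gamma_L(Q,P)$. All three arrays are equivariant, and they have the following properties.
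\begin{enumerate}
\item[(C1)] If $P$ is on $L$, then $\alpha_P(Q)+\beta_L(Q)+\gamma_L(P,Q)=0$ for every $Q$.
\item[(C2)] If $P$ is not on $L$, then $\alpha_P(P)+\beta_L(P)+\gamma_L(P,P)=1$.
\item[(C3)] If $P$ is on $L$, then $\gamma_L(P,P)=t_{(P,L)}^2$.
\end{enumerate}

Next we choose the remaining coordinates. Apply Lemma~\ref{lifting} twice to the family $(x_Q)$, and once to the family $(x_Px_Q)$ indexed by unordered pairs. The last application uses the symmetry of $\gamma_L$. We obtain equivariant families $(v_P)$, $(b_L)$ and $(z_L)$ in $F$ with
$$ T_1(x_Qv_P)=\alpha_P(Q),\qquad T_1(x_Qb_L)=\beta_L(Q),\qquad T_1(x_Px_Qz_L)=\gamma_L(P,Q) $$
for all $P,Q,L$. Let $y_L$ be the unique square root of $z_L$ in $F$. Then $(y_L)$ is also equivariant. Put
$$ W=\{w\in F\,:\, T_1(x_Qw)=0 \mbox{ for every } Q\} $$
and
$$ w_{P,L}=v_P+b_L+x_Py_L^2. $$
The set $W$ is an $F_1$-subspace of $F$, and
$$T_1(x_Qw_{P,L})=\alpha_P(Q)+\beta_L(Q)+\gamma_L(P,Q).$$
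So (C1) and (C2) describe incidence by a coset equation:
\begin{equation}\label{coset}
P \mbox{ is on } L \iff w_{P,L}+W=W.
\end{equation}
If $\varphi=(P,L)$ is a flag, then $T_1(x_Py_L)^2=T_1(x_P^2z_L)=t_\varphi^2$ by (T3) and (C3). Hence $T_1(x_Py_L)=t_\varphi$, and by (T2),
\begin{equation}\label{traces}
T_i(x_Py_L)=T_i(t_\varphi)\quad\mbox{ for } 1\leq i\leq n.
\end{equation}

We can now choose the multiplication. Consider the following $n$ linear equations in the unknowns $\zeta_1,\dots,\zeta_n\in F$:
\begin{equation}\label{system}
\sum_{i=1}^n T_i(t_\varphi)\,\zeta_i=w_{P,L}\quad\mbox{ for every flag } \varphi=(P,L).
\end{equation}
The matrix of this system is $M$, so there is a unique solution. The entries of $M^{-1}$ are in $F_1$, and the right hand sides are in $W$ by (\ref{coset}). Therefore $\zeta_1,\dots,\zeta_n\in W$. Applying $\sigma$ to the equation for $\varphi$ shows that $\sigma(\zeta_1),\dots,\sigma(\zeta_n)$ satisfy the equation for $g(\varphi)$. By uniqueness, $\sigma(\zeta_i)=\zeta_i$ for all $i$.

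Define $*$ by (\ref{product}) with these $\zeta_i$. By Proposition~\ref{KWprop}, $(F,+,*)$ is a presemifield. Since $\sigma$ fixes the $\zeta_i$ and commutes with the traces, it is an automorphism of this presemifield. Define $\pi:B\to\Pi(F,*)$ by
$$ \pi(P)=(x_P,v_P),\qquad \pi(L)=[y_L,b_L]. $$

We verify that $\pi$ is an embedding. As $\zeta_i\in W$, we have $T_i(\zeta_ix_P)=T_i(T_1(\zeta_ix_P))=0$ for all $1\leq i\leq n$ and all $P$. Consequently, for every point $P$ and every line $L$,
\begin{equation}\label{error}
v_P+b_L+x_P*y_L=w_{P,L}+\sum_{i=1}^nT_i(x_Py_L)\,\zeta_i.
\end{equation}
The left hand side is zero exactly when $\pi(P)$ is on $\pi(L)$. If $P$ is on $L$, then the right hand side is zero by (\ref{traces}) and (\ref{system}). If $P$ is not on $L$, then the right hand side belongs to $w_{P,L}+W$, which does not contain zero by (\ref{coset}). So $\pi$ preserves incidence and nonincidence. It is injective on points because the $x_P$ are distinct. It is then injective on lines because distinct lines of $B$ have distinct sets of points.

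Finally, the four families of coordinates are equivariant. So the collineation induced by $\sigma$, which has order $r$, sends $\pi(a)$ to $\pi(g(a))$ for every $a\in B$. This proves Proposition~\ref{completion}, and with it Theorem~\ref{main}.

\subsection{Some consequences}

The proof gives an explicit, doubly exponential bound. Taking $r=1$ and counting the added points, we see that a partial plane with $m$ points, $l\geq 1$ lines and $n$ flags embeds into a semifield plane of order $2^{3^{m+n+2l}}$.

The first corollary says that finiteness forces no configuration theorem.

\begin{cor}
A universal sentence in the language of incidence which holds in all finite projective planes holds in all projective planes.
\end{cor}

\begin{proof}
If the sentence fails in a plane, then it fails in a finite substructure $A$ of that plane. It then fails in every extension of $A$, and one of these is a finite projective plane by Theorem~\ref{thmA}.
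\end{proof}

\begin{cor}
Let $S_1,\dots,S_k$ be mutually orthogonal Latin squares of finite order. For some $q$ there is a set of $q-1$ mutually orthogonal Latin squares of order $q$, the first $k$ of which have $S_1,\dots,S_k$ as their upper left corners.
\end{cor}

\begin{proof}
Form a partial plane whose points are the cells together with $k+2$ further points $\infty_{-1},\infty_0,\dots,\infty_k$. Each row with $\infty_{-1}$ is a line, and so is each column with $\infty_0$. For each symbol of $S_i$, the cells carrying it form a line with $\infty_i$. One last line $\ell$ consists of all the $\infty_i$. Embed this partial plane into a projective plane of finite order $q$, and delete $\ell$ and its points. The resulting affine plane contains all the cells and has $q+1$ parallel classes. Use the classes of $\infty_{-1}$ and $\infty_0$ as rows and columns, listing the original ones first. Each of the other $q-1$ classes gives a Latin square whose entry in a cell is the line of that class through the cell. These squares are mutually orthogonal, and the one given by $\infty_i$ extends $S_i$.
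\end{proof}

We remark that Theorem~\ref{main} treats one partial isomorphism, and we do not know whether it holds for several at once. Our collineations come from automorphisms of a finite field, so the method produces only cyclic groups. A version for several maps would imply that every finite group acts faithfully on a finite projective plane. Indeed, let $A$ consist of $k\geq 4$ points and a line of size two for each pair. If all automorphisms of $A$ extend to collineations of a finite plane, then the symmetric group on $k$ letters acts faithfully on the subplane generated by $A$.

\section{Amalgamation and a Locally Finite Ultrahomogeneous Plane\label{amalgamation}}

In this section we combine Proposition~\ref{completion} with free amalgamation, in the manner of \cite[Section 4]{EG}. Complete partial planes are allowed to be degenerate or empty.

\begin{defn}
Let $B_1$ and $B_2$ be partial planes whose intersection is a common substructure $A$. Their {\it free amalgamation} over $A$ is the structure on $B_1\cup B_2$ whose flags are the flags of $B_1$ and the flags of $B_2$.
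\end{defn}

\begin{lem}\label{free}
If $A$ is complete, then the free amalgamation of $B_1$ and $B_2$ over $A$ is a partial plane.
\end{lem}

\begin{proof}
A $4$-cycle in the amalgamation would contain elements $b_1\in B_1\setminus A$ and $b_2\in B_2\setminus A$. These are not incident, so they are opposite on the cycle. The other two vertices $a,a'$ are incident with both, so they belong to $A$. By completeness, some $b\in A$ is incident with $a$ and $a'$. Then $a,b,a',b_1$ is a $4$-cycle in $B_1$, which is impossible.
\end{proof}

\begin{thm}\label{AP}
Let $B_1,B_2$ be finite partial planes whose intersection is a common complete substructure $A$. Let $g_1\in\Aut(B_1)$ and $g_2\in\Aut(B_2)$ restrict to the same automorphism of $A$. Then there is a finite projective plane which extends $B_1$ and $B_2$ and has a collineation extending $g_1$ and $g_2$. In particular, finite projective planes have the amalgamation property.
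\end{thm}

\begin{proof}
The free amalgamation is a finite partial plane by Lemma~\ref{free}, and $g_1\cup g_2$ is an automorphism of it. Apply Proposition~\ref{completion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Expand each complete partial plane by a binary operation $\vee$. If $a,b$ are two distinct points or two distinct lines, let $a\vee b$ be the element incident with both. Otherwise let $a\vee b=a$. A subset is closed under $\vee$ exactly when it is complete, and every embedding between complete partial planes preserves $\vee$.

Let $\mathcal{K}$ be the class of finite complete partial planes in the expanded language. It is hereditary and has countably many isomorphism types. By Theorem~\ref{AP} it has the amalgamation property, and the case $A=\emptyset$ gives the joint embedding property. By Fra\"{i}ss\'{e}'s theorem \cite[Section 7.1]{Ho}, there is a unique countable ultrahomogeneous structure $U$ whose finitely generated substructures are, up to isomorphism, the members of $\mathcal{K}$. This $U$ is a complete partial plane into which every finite projective plane embeds. So it contains four points with no three on a line, and is a projective plane. Any finite subset of $U$ generates, together with these four points, a finite subplane.

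For uniqueness, let $U'$ be another plane as in the statement. Its finitely generated substructures belong to $\mathcal{K}$, and every member of $\mathcal{K}$ embeds into it by Theorem~\ref{thmA}. Since $U'$ is ultrahomogeneous in the expanded language, it is isomorphic to $U$.
\end{proof}

\begin{cor}\label{subplanes}
Let $A$ be a finite complete partial plane, for example a finite projective plane. Every isomorphism between complete substructures of $A$ extends to a collineation of a finite projective plane extending $A$.
\end{cor}

\begin{proof}
Embed $A$ into $U$. The isomorphism extends to a collineation of $U$, so Theorem~\ref{main} applies.
\end{proof}

We give $\Aut(U)$ the topology of pointwise convergence. By Theorem~\ref{thmC}, if $C\subseteq U$ is finite and complete, then every finite projective plane extending $C$ has an embedding into $U$ which is the identity on $C$.

We also need a criterion of Truss \cite{Tr}, in the form given by Kechris--Rosendal \cite[Section 3]{KR}. For a Fra\"{i}ss\'{e} class $\mathcal{K}$ of finite structures, let $\mathcal{K}_p$ be the class of pairs $(A,p)$, where $A\in\mathcal{K}$ and $p$ is an isomorphism between substructures of $A$. An embedding of $(A,p)$ into $(A',p')$ is an embedding $f:A\to A'$ such that $p'\circ f$ extends $f\circ p$. The criterion states that if $\mathcal{K}_p$ has the joint embedding property and has a cofinal subclass with the amalgamation property, then the automorphism group of the Fra\"{i}ss\'{e} limit has a comeager conjugacy class.

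\begin{proof}[Proof of Theorem~\ref{thmD}]
Let $h\in\Aut(U)$ and let $p$ be its restriction to a finite complete substructure. We find a collineation of $U$ of finite order which extends $p$. Apply Corollary~\ref{subplanes} to a finite subplane containing the domain and range of $p$, and embed the result into $U$ over that subplane. This gives a finite subplane $\Pi_1\subseteq U$ and $g_1\in\Aut(\Pi_1)$ extending $p$. Let $r$ be the order of $g_1$, and enumerate $U$ as $u_1,u_2,\dots$.

Suppose that a finite subplane $\Pi_k\subseteq U$ and $g_k\in\Aut(\Pi_k)$ with $g_k^r=1$ have been defined. Let $C\subseteq U$ be a finite subplane containing $\Pi_k$ and $u_k$. Consider the structure
$$ B=\Pi_k\sqcup\bigl(\mathbb{Z}/r\mathbb{Z}\times(C\setminus\Pi_k)\bigr), $$
in which $(j,c)$ is a point or a line according as $c$ is. Besides the incidences of $\Pi_k$, we make $(j,c)$ incident with $(j,c')$ whenever $c$ is incident with $c'$, and with $g_k^j(a)$ whenever $c$ is incident with $a\in\Pi_k$. Then $B$ is an iterated free amalgamation of $r$ copies of $C$ over $\Pi_k$, so it is a partial plane by Lemma~\ref{free}. We identify $C$ with the copy for $j=0$. The map $(j,c)\mapsto(j+1,c)$ extends $g_k$ to an automorphism of $B$ whose $r$th power is the identity. By Proposition~\ref{completion}, this automorphism extends to a collineation $g_{k+1}$ of a finite plane $\Pi_{k+1}$, with $g_{k+1}^r=1$. We may assume that $C\subseteq\Pi_{k+1}\subseteq U$.

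The union of the $\Pi_k$ is $U$, and the union of the $g_k$ is a collineation of $U$ of order $r$ which extends $p$. Hence the elements of finite order are dense.

For the second assertion, consider the pairs $(A,g)\in\mathcal{K}_p$ in which $g$ is an automorphism of $A$. They form a cofinal subclass by Corollary~\ref{subplanes}. By Theorem~\ref{AP} this subclass has the amalgamation and joint embedding properties. By cofinality, $\mathcal{K}_p$ also has the joint embedding property, and the criterion applies.
\end{proof}

Finally, Theorem~\ref{thmA} and the equivalence of Conant--Kruckman \cite{CK} quoted in the introduction give the following.

\begin{cor}
The theory of existentially closed projective planes has a prime model.
\end{cor}

\end{document}
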